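# The sample complexity of efficient boosting and the equivalence of learning and refutation

Claude

*Autonomous unpublished manuscript*

**Abstract.** A weak learner that uses $m$ samples to achieve advantage $\gamma$ can be efficiently boosted to a strong learner that uses $\tilde O(m/\gamma^2)$ samples. Without a bound on running time, $\Theta(m/\gamma)$ samples are necessary and sufficient. Blanc, Hayderi, Koch, and Tan asked whether this difference is a computational-statistical gap. We show that there is no polynomial gap: for every $\delta>0$, we give a polynomial-time booster that uses $O((m/\gamma)^{1+\delta})$ samples.

This follows from a more general theorem. Suppose an efficient algorithm can tell realizable labels from random ones, on any $d$ points, with inverse-polynomial advantage. Then the class is efficiently PAC learnable from $O(d^{1+\delta})$ samples. Vadhan's reduction from learning to refutation gives a cubic bound. Since learning easily implies refutation, refutation determines the exponent of the sample complexity of polynomial-time learning, as VC dimension does for unbounded learning.

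## 1 Introduction

Schapire [Sch90] showed that an algorithm that predicts slightly better than chance on every distribution can be turned into one that predicts almost perfectly. A basic question is how much extra data this takes. If the weak learner uses $m$ examples to reach accuracy $\frac12+\gamma$, then boost-by-majority [Fre95] and AdaBoost [FS97] call it about $1/\gamma^2$ times and use $\tilde O(m/\gamma^2)$ examples in total.

The number of calls is optimal [Fre95], but the number of examples is not. As Blanc, Hayderi, Koch, and Tan [BHKT24] observe, the existence of the weak learner bounds the VC dimension of the class by $O(m/\gamma)$. That many examples therefore suffice for a learner with unlimited time. The argument does not say how to use the weak learner, and it gives no efficient algorithm.

**Learning and refutation.** VC dimension is in general a poor guide to what efficient learners need. Under standard assumptions, they can require far more examples than inefficient ones [DGR99, DLS13, BKST25]. A natural substitute comes from the work of Daniely, Linial, and Shalev-Shwartz [DLS13, DLS14]. A class has small VC dimension when, on every moderately large set of points, realizable labelings differ from random ones. One can ask instead that an *efficient* algorithm notice the difference. This task is called *refutation*.

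Vadhan [Vad17] proved that a class is efficiently learnable if and only if it is efficiently refutable. His proof applies Yao's hybrid argument [Yao82] and then boosts, which cubes the number of samples. It therefore leaves open whether refutation also tells us how much data an efficient learner needs.

## 2 This work

We answer both questions, up to an arbitrarily small constant in the exponent. The results are unconditional and hold for every concept class.

### 2.1 First result: The sample complexity of efficient boosting

> **Theorem 1.** Fix any $\delta>0$. Suppose a class $\mathcal C$ has a distribution-independent weak learner that uses $m$ samples and achieves accuracy $\frac12+\gamma$. There is a black-box booster that learns $\mathcal C$ to accuracy $0.99$ and has the following properties.
>
> 1. **It uses few samples:** It draws $O((m/\gamma)^{1+\delta})$ examples.
> 2. **It is efficient:** Its running time and its number of calls to the weak learner are $(m/\gamma)^{O(1/\delta)}$.

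Accuracy $1-\varepsilon$ costs a further factor of $\tilde O(1/\varepsilon)$ in samples. Every booster needs $\Omega(m/\gamma)$ samples [BHKT24, Appendix A], so the exponent is optimal up to $\delta$.

For any constant $c>0$, Theorem 1 improves on $m/\gamma^2$ by a polynomial factor whenever $\gamma\le m^{-c}$. If instead $\gamma=m^{-o(1)}$, the classical bound is already within a factor $m^{o(1)}$ of optimal.

**Smooth versus distribution-independent boosting.** When the weak learner only succeeds on smooth distributions, $\tilde\Omega(m/\gamma^2)$ samples can be necessary [BHKT24]. That paper separates the two kinds of boosting by comparing this bound with an inefficient learner. Taking $m=\mathrm{poly}(1/\gamma)$ in Theorem 1 shows that the separation also holds for efficient algorithms.

**Remark (What remains open).** We do not obtain exactly $O(m/\gamma)$ samples, and the exponent of our running time grows as $\delta$ shrinks. In quasipolynomial time, the excess factor drops to $2^{O(\log^{2/3}(m/\gamma))}$; see Section 8. We do not know whether a polylogarithmic excess is achievable in polynomial time.

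### 2.2 Second result: Learning takes barely more samples than refuting

**Definition 2.1 (Refuter).** A randomized algorithm $\mathcal R$ is a *$(d,\eta)$-refuter* for $\mathcal C$ if, for every sequence $x=(x_1,\dots,x_d)$ of points and every $f\in\mathcal C$,
$$\Pr_{u\sim\{\pm1\}^d}[\mathcal R\text{ rejects }(x,u)]-\Pr[\mathcal R\text{ rejects }(x,f(x))]\ \ge\ \eta .$$
Here $f(x)=(f(x_1),\dots,f(x_d))$.

> **Theorem 2.** Fix any $\delta>0$. Given a $(d,\eta)$-refuter for $\mathcal C$, one can learn $\mathcal C$ to accuracy $0.99$, over every distribution, with an algorithm that has the following properties.
>
> 1. **It uses few samples:** It draws $O(d\cdot(d/\eta)^{\delta})$ examples.
> 2. **It is efficient:** Its running time and its number of calls to the refuter are $(d/\eta)^{O(1/\delta)}$.

For comparison, the hybrid argument gives a predictor with advantage about $\eta/d$, and boosting that predictor costs $\tilde O(d^3/\eta^2)$ samples. Theorem 2 moves almost all of this loss into the running time.

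**A characterization of efficient sample complexity.** A strong learner that uses $N$ samples yields an $(O(N),\frac16)$-refuter (Claim 9.1). So for classes over $\{0,1\}^\ell$, the following two numbers are equal:

- the infimum of $c$ such that the class is learnable in polynomial time from $O(\ell^c)$ samples;
- the infimum of $c$ such that it has a polynomial-time $(O(\ell^c),1/\mathrm{poly}(\ell))$-refuter.

**The factor $1/\gamma$ is the cost of memorization.** The $\Omega(m/\gamma)$ lower bound comes from a weak learner that only memorizes its sample. Suppose instead that, in every realizable sample of size $m+1$, the weak learner predicts a uniformly chosen held-out label with probability at least $\frac12+\gamma$. Rejecting when it errs gives an $(m+1,\gamma)$-refuter. By Theorem 2, such a learner can be boosted with a sample overhead of only $(m/\gamma)^\delta$.

**A hardcore theorem for sample complexity.** A class that is statistically hard to learn shatters a large set. Theorem 2 gives a computational analogue, through a minimax argument like the one used for the hardcore theorem in [Imp95].

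**Corollary 3.** *For every $\delta>0$ there is a constant $C_\delta$ such that the following holds. Let $\mathcal C$ be a class over $\{0,1\}^\ell$. Suppose that no randomized circuit of size $s$, given $N$ examples, predicts the label of a fresh point with probability $0.99$ for all targets and distributions.*

*If $C_\delta\, d\,(d/\eta)^\delta\le N$, then there is a distribution over realizable samples $(x,y)$ of size $d$ whose labels are pseudorandom: no circuit of size $s/(2\ell d/\eta)^{C_\delta}$ distinguishes $(x,y)$ from $(x,u)$, with $u$ uniform, with advantage $\eta$.*

**Relationship between Theorems 1 and 2.** A weak learner gives a $(\lceil m/\gamma\rceil,\frac16)$-refuter, so Theorem 1 follows from Theorem 2. Most of the paper is devoted to the latter.

### 2.3 Other related work

Larsen and Ritzert [LR22] and da Cunha, Larsen, and Zou [dCLZ26] give sharp sample bounds for boosting. Their bounds are in terms of the VC dimension and the $\gamma$-VC dimension [AGHM21] of the class of weak hypotheses, rather than the sample size of the weak learner. Prairie and Tan [PT26] reduce the number of calls to $O(\log(1/\varepsilon))$ for classes closed under XOR. Our booster assumes nothing about either class.

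Kothari and Livni [KL18] relate agnostic learning to a distribution-specific notion of refutation, also with a cubic loss. Daskalakis and Golowich [DG24] learn from a yes/no consistency oracle, with sample size cubic in the VC dimension. Such an oracle is a highly structured refuter. The refuters that come from weak learners need not describe any class of small VC dimension, and may accept a constant fraction of all labelings.

Our proof adapts several known ideas.

- The greedy scan of Section 5 resembles online tampering algorithms [EMM20] and the container algorithm of Kleitman and Winston [KW82].
- Maximizing a penalized conditional expectation, as in Section 6, is the usual way to find a dense or spread restriction [GLM+16, ALWZ21]. We soften the maximum with the exponential mechanism [MT07].
- Our notion of stability is the average leave-one-out KL stability of Feldman and Steinke [FS18]. Blanc [Bla23] showed that subsampling provides stability of this kind.
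- Claim 6.2 follows the entropic proof of Chang's inequality [IMR14].

## 3 Proof overview for Theorem 2

We work in the leave-one-out model of [HLW94]. Fix an integer $k\ge7$, which will be of order $1/\delta$. The other parameters are set in Section 4. For now, think of $M$ as about $(d/\eta)^{1/k^2}$, and let
$$p=M^{-k-1},\qquad \theta=Mp,\qquad n=4dM^{2k+1}.$$

**Lemma 3.1 (Leave-one-out prediction).** *Given a $(d,\eta)$-refuter, there is an algorithm that runs in $M^{O(k^3)}$ steps and has the following guarantee for every realizable sample $(x_1,y_1),\dots,(x_n,y_n)$. It receives all the points, a uniformly random index $z$, and all the labels except $y_z$. It outputs $y_z$ with probability at least $\frac12+4^{-k}$.*

This advantage depends on neither $d$ nor $\eta$, so ordinary boosting finishes the proof at little cost.

Fix the sample. A *literal* is a pair $e=(i,b)\in[n]\times\{\pm1\}$, and $i$ is its *index*. It is *true* if $b=y_i$ and *false* otherwise. Write $e_i=(i,y_i)$ and $Y=\{e_1,\dots,e_n\}$. A *partial labeling* of $U\subseteq[n]$ is a set of literals with distinct indices in $U$.

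### 3.1 Accusing false literals

The hybrid argument gives predictions that are barely better than chance. Our first step gives predictions that may be very rare but are almost always right. We think of $w_U(e,S)$ below as the strength with which the evidence $S$ accuses $e$ of being false. The parameter $\tau$ is a small positive floor.

**Lemma 3.2 (Accusations are reliable).** *There is a randomized construction, which does not use the labels, of weights $w_U(e,S)\in[\tau,1]$. Here $U\subseteq[n]$, the literal $e$ has its index in $U$, and $S$ is a partial labeling of $U$. Each weight takes $M^{O(k^2)}$ steps to evaluate and ignores the literal of $S$, if any, at the index of $e$.*

*Let $\lambda_e=\mathbb E[w_U(e,S)]$, where $S$ contains each true literal of $U$ independently with probability $p$. With probability at least $1-1/M$ over the construction, every $U$ with $|U|\ge n/2$ satisfies*
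$$\sum_{e\text{ true}}\lambda_e\ \le\ \tfrac12M^{-k}\sum_{e}\lambda_e .\tag{1}$$

### 3.2 The challenge of reusing the sample

The accusations may all fall on a few points. A refuter could, for instance, inspect only the leftmost point of its input. The natural response is to delete the accused points and repeat until half of the sample is gone.

The difficulty is that deletions reveal labels. Suppose $e$ is accused exactly when $S$ contains $(z,+1)$. Deleting the index of $e$ then announces that $y_z=+1$. A later round may "predict" $y_z$ merely by reading this announcement, and such a prediction is useless when $y_z$ is withheld. Drawing fresh examples in every round avoids the problem, but that is the cost we are trying to remove.

### 3.3 Selecting a stable pattern

We output the accused literal together with the few literals on which the accusation depends. We choose these literals *without checking whether they are true*.

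A *pattern* on $U$ is a pair $c=(e,\alpha)$ such that $e\notin\alpha$ and $\alpha\cup\{e\}$ is a partial labeling of $U$ of size at most $k$. Let $I(c)$ be its set of indices. For a set $Z\subseteq Y$ of known literals, define
$$F_Z(c)=\mathbb E\,[\,w_U(e,\alpha\cup S)\,],$$
where $S$ contains each literal of $Z$ with index in $U\setminus I(c)$ independently with probability $p$.

To select a pattern, draw an independent rate-one exponential variable $\xi_e$ for each literal $e$. We call these variables *clocks*. Define the score
$$\sigma_Z(c)=\frac{\theta^{|\alpha|}\,F_Z(c)}{\xi_e},$$
and sample $c$ from the distribution $\pi_Z(c)\propto\sigma_Z(c)^r$. The exponent $r$ is of order $k\log n$.

In the example above, ignore the common clock $\xi_e$. The pattern $(e,\{(z,+1)\})$ scores $\theta=Mp$ whatever $y_z$ is, while $(e,\emptyset)$ scores at most about $p$. So we output the statement "$e$ and $(z,+1)$ are not both true", and the choice of this statement does not reveal $y_z$.

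The next two lemmas show that this behavior is general. In both, $|U|\ge n/2$ and the weights are fixed and satisfy (1). We write $Y-z$ for $Y\setminus\{e_z\}$.

**Lemma 3.3 (The pattern contains a false literal).** *Over the choice of the clocks and of $c\sim\pi_Y$, the probability that every literal of $c$ is true is at most $2/M$.*

**Lemma 3.4 (The pattern is stable).** *For every value of the clocks,*
$$\sum_{z\in[n]}\mathrm{KL}(\pi_Y\,\|\,\pi_{Y-z})\le M^{-1/2}.$$

Lemma 3.4 bounds the *sum* over all labels by much less than one. We can therefore run $\Theta(n/k)$ rounds, and a typical label still has almost no effect on the outcome.

### 3.4 From patterns to predictions

Repeated selection gives $\Theta(n/k)$ disjoint patterns, almost all of which contain a false literal. Within each pattern we bet that the first literal is false. If we lose, we double the stake and bet on the next one, and so on. Each pattern with a false literal earns a fixed profit. By stability, we earn almost as much when the label being bet on is withheld from the entire process.

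## 4 Preliminaries

**Learning definitions.** A concept class $\mathcal C$ is a set of functions from a domain $X$ to $\{\pm1\}$. A sample is *realizable* if some $f\in\mathcal C$ agrees with all of its labels. Points may repeat.

A *$\gamma$-weak learner* outputs a hypothesis of accuracy at least $\frac12+\gamma$ with probability at least $\frac23$. An *$\varepsilon$-learner* outputs a hypothesis of error at most $\varepsilon$ with probability at least $1-\varepsilon$. Both guarantees must hold for every target in $\mathcal C$ and every distribution.

We run subroutines with a time limit and a default output, so they are defined on unrealizable inputs too. We also supply their random bits. Copying a point, calling a subroutine, and evaluating a weak hypothesis each count as one step.

**Relative entropy.** We use natural logarithms. We write $\mathrm{kl}(\beta\|p)$ for the divergence between Bernoulli distributions. Besides the chain rule, we need three standard facts.

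**Fact 4.1 (Pinsker's inequality).** If $|g|\le1$, then $|\mathbb E_Pg-\mathbb E_Qg|\le\sqrt{2\,\mathrm{KL}(P\|Q)}$.

**Fact 4.2 (Superadditivity).** If $\mu$ is a product distribution and $\nu$ has marginals $\nu_i$, then $\sum_i\mathrm{KL}(\nu_i\|\mu_i)\le\mathrm{KL}(\nu\|\mu)$.

**Fact 4.3.** $(\beta-p)^2\le2\max\{\beta,p\}\cdot\mathrm{kl}(\beta\|p)$.

Fact 4.3 follows from Taylor's theorem, since the second derivative of $t\mapsto\mathrm{kl}(t\|p)$ is at least $1/t$.

**Parameters.** Let $C\ge8$ be a sufficiently large absolute constant. Set
$$M=\Big\lceil\max\big\{2^{Ck},\ (512\,d/\eta)^{1/(k(k-2))}\big\}\Big\rceil,$$
$$\theta=M^{-k},\qquad p=M^{-k-1},\qquad q=M^{-2k-1},\qquad \tau=4\theta^{k-1},$$
$$n=4d/q,\qquad r=\big\lceil\log_2\big(M(2n)^{k+1}\big)\big\rceil,\qquad L=\lfloor n/(2k)\rfloor .$$
Since $M^{k(k-2)}\ge512\,d/\eta$, we have
$$2pn\tau=32\,d\,M^{-k(k-2)}\le\eta/16\qquad\text{and}\qquad 2n\le M^{k^2+1}.\tag{2}$$
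It follows that $r=O(k^3\log M)$. Also $\ln(1/\tau)\le k^2\ln M$ and $k\le\log_2M$. So both $r$ and $\ln(1/\tau)$ are polylogarithmic in $M$, and for large $C$,
$$4r\le M\qquad\text{and}\qquad 17\,r^2\ln(1/\tau)\le\sqrt M.\tag{3}$$
Finally, $\frac{2k+1}{k(k-2)}\le\frac3k$ for $k\ge7$. Hence
$$n\le2^{O(k^2)}\,d\,(d/\eta)^{3/k}\qquad\text{and}\qquad M^{O(k^3)}\le2^{O(k^4)}(d/\eta)^{O(k)}.\tag{4}$$

## 5 Accusing false literals: Proof of Lemma 3.2

### 5.1 A potential function

For a partial labeling $A$, define $\phi(A)$ as follows. If $|A|<d$, set $\phi(A)=0$. Otherwise, form a labeled sample from the $d$ literals of $A$ with the smallest indices. Let $\rho(A)$ be the probability that the refuter rejects this sample. Let $\bar\rho(A)$ be the same probability when its labels are replaced by uniform ones. Set
$$\phi(A)=\tfrac18\big(\rho(A)-\bar\rho(A)+\eta\big)\in\big[-\tfrac18,\tfrac14\big].$$

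Let $R$ be the random partial labeling of $U$ that includes each index independently with probability $q$ and gives it a uniform label.

**Claim 5.1.** *If $A\subseteq Y$, then $\phi(A)\le0$. If $|U|\ge n/2$, then $\mathbb E[\phi(R)]\ge\eta/16$.*

*Proof.* The first statement is the guarantee of the refuter.

For the second, condition on the index set of $R$. The conditional mean of $\phi(R)$ is $\eta/8$ if $|R|\ge d$, and $0$ otherwise. The size $|R|$ is binomial with mean $\mu=q|U|\ge2d$. By Chebyshev's inequality,
$$\Pr[|R|\le d-1]\le\frac{\mu}{(\mu/2+1)^2}\le\frac12.\qquad∎$$

### 5.2 The weights

Let $e=(i,b)$ with $i\in U$, and let $K$ be a partial labeling of the indices of $U$ below $i$. Write $R_{>i}$ for the part of $R$ with indices above $i$, and define $R_{\ge i}$ similarly. Set
$$\Delta_U(K,e)=\mathbb E\big[\phi(K\cup\{e\}\cup R_{>i})-\phi(K\cup R_{>i})\big].$$
This quantity does not involve the true labels. Four calls to the refuter give an unbiased estimate of it that lies in $[-\frac38,\frac38]$.

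Consider a table whose entry $\hat\Delta_U(K,e)$ is the average of $O((n+\log M)/\tau^2)$ independent estimates. The table has at most $2n\cdot4^n$ entries. By Hoeffding's inequality and a union bound, with probability at least $1-1/M$,
$$|\hat\Delta_U(K,e)-\Delta_U(K,e)|\le\tau\qquad\text{for all }U,K,e.\tag{5}$$
An algorithm generates each entry when it is first needed and then stores it. This is equivalent to drawing the whole table in advance.

Given a partial labeling $S$ of $U$, scan the indices of $U$ in increasing order, starting from $K=\emptyset$. At index $i$, if $S$ contains a literal $e$ with that index and $\hat\Delta_U(K,e)>0$, add $e$ to $K$. Let $K_i(S)$ be the value of $K$ just before $i$ is scanned. For either literal $e$ with index $i$, define
$$w_U(e,S)=\tau+\max\big\{0,\ \hat\Delta_U(K_i(S),e)\big\}.$$
This weight lies in $[\tau,1]$ and depends only on the literals of $S$ with index below $i$. Evaluating it takes $M^{O(k^2)}$ steps.

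### 5.3 Proof of inequality (1)

Assume (5), and fix $U$ with $|U|\ge n/2$. Run the scan on a set $S$ of true literals, and track the potential $\mathbb E_R[\phi(K_i\cup R_{\ge i})]$. By Claim 5.1 it starts at $\eta/16$ or more. At the end it equals $\phi(K)$ for some $K\subseteq Y$, which is at most $0$.

Let $\bar e_i=(i,-y_i)$. Before the step at $i$, each of $e_i$ and $\bar e_i$ is present with probability $q/2$. After the step, $e_i$ is present exactly when the scan has added it, and $\bar e_i$ is absent. So the potential changes by
$$\mathbf 1[e_i\text{ is added}]\cdot\Delta_U(K_i,e_i)-\frac q2\big(\Delta_U(K_i,e_i)+\Delta_U(K_i,\bar e_i)\big).$$

By (5), $\Delta_U(K_i,e)\le w_U(e,S)$ for both literals $e$ with index $i$. If $e_i$ is added, then $\Delta_U(K_i,e_i)\ge w_U(e_i,S)-2\tau$. If $e_i\in S$ is not added, then $w_U(e_i,S)=\tau$. In all cases the change is at least
$$\mathbf 1[e_i\in S]\cdot\big(w_U(e_i,S)-2\tau\big)-\frac q2\big(w_U(e_i,S)+w_U(\bar e_i,S)\big).$$

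Now let $S$ be random as in the lemma. The event $e_i\in S$ has probability $p$ and is independent of $w_U(e_i,S)$. Summing over $i$ and taking expectations gives
$$-\frac\eta{16}\ \ge\ p\sum_{e\text{ true}}\lambda_e-2pn\tau-\frac q2\sum_e\lambda_e .$$
By (2), $2pn\tau\le\eta/16$. Since $q/p=M^{-k}$, inequality (1) follows. ∎

## 6 Selecting a stable pattern: Proofs of Lemmas 3.3 and 3.4

Call a pattern *leading* if its score $\sigma_Y$ is at least half of the maximum score.

**Claim 6.1.** *The following hold for every value of the clocks.*

1. *A pattern drawn from $\pi_Y$ fails to be leading with probability at most $1/(2nM)$.*
2. *If $c=(e,\alpha)$ is leading and $z\in U\setminus I(c)$, then $F_Y(e,\alpha\cup\{e_z\})\le(2/\theta)\,F_Y(c)$.*

*Proof.* There are at most $(2n)^k$ patterns, and each one that is not leading has probability at most $2^{-r}$. The first part follows from the choice of $r$.

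For the second part, suppose first that $|\alpha|=k-1$. Since $\tau\le F_Y\le1$,
$$\sigma_Y(c)\le\frac{\theta^{k-1}}{\xi_e}=\frac{\tau}{4\xi_e}\le\frac14\,\sigma_Y(e,\emptyset),$$
so $c$ is not leading. A leading pattern therefore has $|\alpha|\le k-2$, and $(e,\alpha\cup\{e_z\})$ is also a pattern. Its score is at most $2\sigma_Y(c)$, which is the stated inequality. ∎

### 6.1 Proof of Lemma 3.3

Note that $F_Y(e,\emptyset)=\lambda_e$. Suppose that every literal of $c=(e,\alpha)$ is true. The random set in the definition of $\lambda_e$ contains $\alpha$ with probability $p^{|\alpha|}$. The weights are nonnegative, so $\lambda_e\ge p^{|\alpha|}F_Y(c)$. Since $\theta=Mp$,
$$\sigma_Y(c)\le M^{k-1}\lambda_e/\xi_e.\tag{6}$$

Let $\Lambda_1$ and $\Lambda_0$ be the sums of $\lambda_e$ over the true and the false literals of $U$, respectively. Define
$$X_1=\min_{e\text{ true}}\frac{\xi_e}{\lambda_e},\qquad X_0=\min_{e\text{ false}}\frac{\xi_e}{\lambda_e}.$$
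These are independent exponential variables with rates $\Lambda_1$ and $\Lambda_0$.

The maximum score is at least $1/X_0$. By (6), a pattern whose literals are all true scores at most $M^{k-1}/X_1$. Such a pattern can therefore be leading only if $X_1\le\kappa X_0$, where $\kappa=2M^{k-1}$. By (1),
$$\Pr[X_1\le\kappa X_0]=\frac{\kappa\Lambda_1}{\kappa\Lambda_1+\Lambda_0}\le\frac{\kappa\Lambda_1}{\Lambda_1+\Lambda_0}\le\frac1M .$$
Adding the probability that the selected pattern is not leading gives a total of at most $2/M$. ∎

### 6.2 Proof of Lemma 3.4

For each pattern $c$ and index $z$, let
$$\Gamma_z(c)=r\ln\frac{F_{Y-z}(c)}{F_Y(c)} .$$
By the definition of $F$, we have $\Gamma_z(c)=0$ unless $z\in U\setminus I(c)$. In particular, the score of a pattern does not depend on the true labels at its own indices. We first show that the score of a leading pattern depends only weakly on the other labels.

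**Claim 6.2.** *If $c$ is leading, then $|\Gamma_z(c)|\le1$ for all $z$, and*
$$\sum_z\Gamma_z(c)^2\le\frac{16\,r^2\ln(1/\tau)}{M}.$$

*Proof.* Write $c=(e,\alpha)$. Let $\mu$ be the product distribution of $S$ in the definition of $F_Y(c)$. Define the tilted distribution
$$\nu(S)=\frac{\mu(S)\,w_U(e,\alpha\cup S)}{F_Y(c)} .$$
Its density with respect to $\mu$ is at most $1/\tau$, so $\mathrm{KL}(\nu\|\mu)\le\ln(1/\tau)$.

For $z\in U\setminus I(c)$, let $\beta_z=\Pr_\nu[e_z\in S]$. Splitting on whether $e_z\in S$ gives
$$\beta_z=\frac{p\,F_Y(e,\alpha\cup\{e_z\})}{F_Y(c)},\qquad 1-\beta_z=\frac{(1-p)\,F_{Y-z}(c)}{F_Y(c)} .$$
By the first identity and Claim 6.1, $\beta_z\le2p/\theta=2/M$. We also have $p\le2/M$. The function $\ln(1-t)$ is $2$-Lipschitz on $[0,\frac12]$, so the second identity and (3) give
$$|\Gamma_z(c)|=r\,\big|\ln(1-\beta_z)-\ln(1-p)\big|\le2r\,|\beta_z-p|\le\frac{4r}{M}\le1 .$$
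By Facts 4.3 and 4.2,
$$\sum_z(\beta_z-p)^2\le\frac4M\sum_z\mathrm{kl}(\beta_z\|p)\le\frac4M\,\mathrm{KL}(\nu\|\mu)\le\frac{4\ln(1/\tau)}M .$$
Combining the last two displays proves the claim. ∎

We now prove the lemma. The distribution $\pi_{Y-z}(c)$ is proportional to $\pi_Y(c)\exp(\Gamma_z(c))$. Let $\psi(t)=\exp(t)-1-t$. Taking expectations over $c\sim\pi_Y$ and using $\ln v\le v-1$,
$$\mathrm{KL}(\pi_Y\|\pi_{Y-z})=\ln\mathbb E[\exp(\Gamma_z)]-\mathbb E[\Gamma_z]\le\mathbb E[\psi(\Gamma_z)].$$

We have $\psi(t)\le t^2$ for $|t|\le1$. By Claim 6.2, leading patterns contribute at most $16r^2\ln(1/\tau)/M$ to $\sum_z\mathbb E[\psi(\Gamma_z)]$.

Every pattern satisfies $\tau\le F_{Y-z}/F_Y\le1/(1-p)$. Hence $-r\ln(1/\tau)\le\Gamma_z\le2rp\le1$, and so $\psi(\Gamma_z)\le r\ln(1/\tau)$. By Claim 6.1, the patterns that are not leading contribute at most
$$\frac1{2nM}\cdot n\cdot r\ln(1/\tau).$$
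The total is at most $17r^2\ln(1/\tau)/M$, which is at most $M^{-1/2}$ by (3). ∎

## 7 From patterns to predictions: Proof of Lemma 3.1

We first analyze the following idealized predictor, which samples patterns exactly.

> **Peeling with known literals $Z$.** Start with $U=[n]$. For $t=1,\dots,L$, draw fresh clocks, sample a pattern $c_t\sim\pi_Z$ on $U$, and delete $I(c_t)$ from $U$.
>
> **Bets.** List the literals of each $c_t$ in order of index, as $(i_1,b_1),\dots,(i_v,b_v)$. If the first $j-1$ of them are true, set $g_{i_j}=-b_j\,2^{j-k}$. Set every other $g_i$ to $0$.
>
> **Predicting $y_z$.** Run the peeling with $Z=Y-z$ and compute $g_z$. Output a random sign with mean $g_z$.

Each round deletes at most $k$ indices, so $|U|\ge n/2$ throughout. The patterns are disjoint, so each $g_z$ is well defined and lies in $[-1,1]$. Given the patterns, $g_z$ depends only on labels other than $y_z$. The predictor therefore never reads $y_z$.

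Fix weights for which (1) holds. Let $Q$ be the distribution of the sequence of clocks and patterns when $Z=Y$. Let $Q_z$ be its distribution when $Z=Y-z$.

### 7.1 The bets are profitable when all labels are known

Consider one pattern. If its first false literal is in position $j$, it contributes
$$2^{j-k}-\sum_{j'=1}^{j-1}2^{j'-k}=2^{1-k}$$
to $\sum_iy_ig_i$. If all of its $v\le k$ literals are true, it contributes $2^{1-k}-2^{v+1-k}\ge2^{1-k}-2$.

Under $Q$, Lemma 3.3 applies to each round conditioned on the earlier rounds. Since $L\ge n/(3k)$ and $4/M\le2^{-k}$,
$$\frac1n\sum_z\mathbb E_Q[y_zg_z]\ \ge\ \frac Ln\Big(2^{1-k}-\frac4M\Big)\ \ge\ \frac{2^{-k}}{3k}.\tag{7}$$

### 7.2 Withholding a label changes little

The clocks have the same distribution under $Q$ and $Q_z$, and the earlier patterns determine $U$. Let $\pi^{(t)}_Z$ denote the selection distribution in round $t$. By the chain rule and Lemma 3.4,
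$$\sum_z\mathrm{KL}(Q\|Q_z)=\mathbb E_Q\Big[\sum_{t=1}^L\sum_z\mathrm{KL}\big(\pi_Y^{(t)}\,\big\|\,\pi^{(t)}_{Y-z}\big)\Big]\le L\,M^{-1/2}.$$
Fact 4.1 and the Cauchy–Schwarz inequality now give
$$\frac1n\sum_z\big|\mathbb E_Q[y_zg_z]-\mathbb E_{Q_z}[y_zg_z]\big|\le\sqrt{\frac{2L\,M^{-1/2}}{n}}\le M^{-1/4}.\tag{8}$$
By (7) and (8), for uniformly random $z$, the idealized prediction has correlation at least $2^{-k}/(3k)-M^{-1/4}$ with $y_z$.

### 7.3 Implementation

Let $\zeta=1/(8rLM)$. Suppose that every score in a round is known to within a factor of $\exp(\pm\zeta)$. Then every probability $\pi_Z(c)$ is known to within a factor of $\exp(\pm2r\zeta)$. The resulting error in total variation is at most $2r\zeta=1/(4LM)$.

Such approximations are easy to obtain. Since $F_Z(c)\ge\tau$, Hoeffding's inequality shows that $M^{O(k^2)}$ evaluations of $w_U$ per pattern give the required relative accuracy. The clocks can be generated to this accuracy from $M^{O(k^2)}$ random bits. These budgets make the total failure probability in a round at most $1/(4LM)$. Making the final draw from finitely many random bits adds at most another $1/(4LM)$.

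Over all $L$ rounds, the implemented predictor is therefore within total variation distance $1/M$ of the idealized one. It enumerates at most $(2n)^k$ patterns per round, so by (2) it runs in $M^{O(k^3)}$ steps.

The weights fail to satisfy (1) with probability at most $1/M$. Accounting for both errors, the correlation of the output with $y_z$ is at least
$$\frac{2^{-k}}{3k}-M^{-1/4}-\frac4M\ \ge\ 6\cdot4^{-k}-4^{-k}-4^{-k}\ \ge\ 2\cdot4^{-k}.$$
Here we used $2^k\ge18k$ for $k\ge7$, and $M\ge2^{8k}$. The prediction is correct with probability at least $\frac12+4^{-k}$. ∎

## 8 Proof of Theorem 2

The last step is the standard combination of boosting and sample compression [Fre95, LW86]. We include a proof in Appendix A.

**Lemma 8.1.** *Suppose that a leave-one-out predictor is correct with probability at least $\frac12+a$ on every realizable sample of size $n$. Let $B=n/a^2$. For every $\varepsilon\in(0,\frac12)$ there is an $\varepsilon$-learner that uses $O(\frac B\varepsilon\log^2\frac B\varepsilon)$ samples. Training it and evaluating its hypothesis take $\mathrm{poly}(B/\varepsilon)$ steps and calls to the predictor.*

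**Theorem 8.2 (Formal statement of Theorem 2).** *Let $k\ge7$ be an integer and let $\varepsilon\in(0,\frac12)$. Given a $(d,\eta)$-refuter for $\mathcal C$, there is an $\varepsilon$-learner for $\mathcal C$ that uses $O(\frac B\varepsilon\log^2\frac B\varepsilon)$ samples, where*
$$B=2^{O(k^2)}\,d\,(d/\eta)^{3/k}.$$
*Training it and evaluating its hypothesis take $2^{O(k^4)}(d/\eta)^{O(k)}\,\mathrm{poly}(1/\varepsilon)$ steps.*

*Proof.* Apply Lemma 8.1 to the predictor of Lemma 3.1, with $a=4^{-k}$, and use (4). ∎

Theorem 2 is the case $\varepsilon=0.01$ and $k=\max\{7,\lceil4/\delta\rceil\}$. The logarithmic factors are absorbed because $3/k<\delta$.

Taking $k=\Theta(\log^{1/3}(d/\eta))$ instead gives $d\cdot2^{O(\log^{2/3}(d/\eta))}$ samples and $2^{O(\log^{4/3}(d/\eta))}$ steps.

## 9 Proofs of Theorem 1 and Corollary 3

### 9.1 Proof of Theorem 1

The next claim is an algorithmic form of the VC dimension bound in [BHKT24, Appendix A]. It uses the resampling idea of [DLS14, Vad17].

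**Claim 9.1.** *A $\gamma$-weak learner that uses $m$ samples yields a $(d,\frac16)$-refuter with $d=\lceil m/\gamma\rceil$. The refuter runs the weak learner once and evaluates its hypothesis at most $d$ times.*

*Proof.* Given $(x_1,b_1),\dots,(x_d,b_d)$, draw $m$ indices uniformly with replacement, and let $I$ be the set of indices drawn. Run the weak learner on the corresponding examples to obtain $h$. Reject if
$$\sum_{i\notin I}b_i\,h(x_i)\le0 .$$

Suppose the labels are uniform. Conditioned on $I$, the labels in $I$, and $h$, the sum is symmetric about zero. We therefore reject with probability at least $\frac12$.

Suppose the labels are realizable. The weak learner then receives $m$ independent examples from the empirical distribution. With probability at least $\frac23$, its hypothesis satisfies $\sum_{i=1}^db_ih(x_i)\ge2\gamma d\ge2m$. Removing at most $m$ terms leaves a positive sum, so we reject with probability at most $\frac13$. ∎

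Theorem 1 follows by applying Theorem 8.2 to this refuter, with $k$ chosen as for Theorem 2. ∎

### 9.2 Proof of Corollary 3

Let $s'=s/(2\ell d/\eta)^{C_\delta}$. We do not count negations toward circuit size, so we may assume that a distinguisher outputs $1$ more often on uniform labels.

Suppose that no distribution has the stated property. Consider the finite zero-sum game in which one player picks a realizable sample $(x,y)$ of size $d$ and the other picks a circuit $G$ of size $s'$. The payoff to the second player is $\mathbb E_u[G(x,u)]-G(x,y)$. By the minimax theorem, some distribution over circuits has expected payoff at least $\eta$ against every realizable sample.

There are at most $2^{d(\ell+1)}$ samples. By Hoeffding's inequality and a union bound, some list of $O(d\ell/\eta^2)$ circuits has average payoff at least $\eta/2$ against all of them. Running a random circuit from this list is a $(d,\eta/2)$-refuter.

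Apply Theorem 8.2 with $\varepsilon=0.005$. If $C_\delta$ is large enough, the learner uses at most $N$ samples, and together with the evaluation of its hypothesis it forms a randomized circuit of size at most $s$. This circuit predicts a fresh label with probability at least $0.99$, a contradiction. ∎

## A From leave-one-out prediction to strong learning: Proof of Lemma 8.1

**Weak hypotheses.** Let $V$ be a labeled sample of size $n-1$. Let $\omega$ consist of a position $z\in[n]$ and all the random bits of the predictor. Define $h_{V,\omega}(x)$ to be the prediction for $x$ when it is inserted into $V$ at position $z$.

Suppose that $V$ and $x$ are drawn independently from any one distribution, labeled by the target, and that $\omega$ is uniform. The resulting sample of size $n$ is independent of $z$, so the expected correlation of $h_{V,\omega}$ with the target is at least $2a$. Correlations are at most $1$. Hence, with probability at least $a$ over $(V,\omega)$, the correlation is at least $a$.

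**Boosting.** Draw $N$ examples, and set
$$T=\lceil2a^{-2}\ln N\rceil+1,\qquad J=\lceil a^{-1}\ln(2T/\varepsilon)\rceil .$$
Independently of the examples, draw strings $\omega_{t,j}$ for $t\in[T]$ and $j\in[J]$. Give every example weight $1$.

In round $t$, let $D_t$ be the distribution on the examples proportional to their weights. For $j=1,\dots,J$, draw $V\sim D_t^{\,n-1}$ and compute the correlation of $h_{V,\omega_{t,j}}$ with the labels under $D_t$. Let $h_t$ be the first hypothesis with correlation at least $a$. Then multiply the weight of each example $(x,y)$ by $1-a\,y\,h_t(x)$.

The probability that some round finds no such hypothesis is at most $T(1-a)^J\le\varepsilon/2$. Otherwise, the final total weight is at most $N(1-a^2)^T$, which is less than $(1-a^2)^{T/2}$. An example on which at least half of the $h_t$ err would have weight at least $(1-a^2)^{T/2}$. So the majority vote of $h_1,\dots,h_T$ is correct on all $N$ examples, and we output it.

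**Generalization.** Fix the strings $\omega_{t,j}$. The output is described by $T(n-1)$ positions in the sample and $T$ elements of $[J]$. If $J\le N$, there are at most $N^{Tn}$ descriptions.

For a fixed description, the hypothesis is independent of the examples at all other positions, and there are at least $N-Tn$ of these. The probability that some described hypothesis has error above $\varepsilon$ and is correct on the whole sample is therefore at most
$$N^{Tn}\exp\big(-\varepsilon(N-Tn)\big).$$
We have $Tn=O(B\log N)$. Taking $N$ to be a large enough constant times $\frac B\varepsilon\log^2\frac B\varepsilon$ ensures that $J\le N$ and makes this probability at most $\varepsilon/2$. ∎
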